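\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathscr O}
\newcommand{\cC}{\mathscr C}
\newcommand{\cN}{\mathcal N}
\newcommand{\CH}{\mathrm{CH}}
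\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Hom}{\mathrm{Hom}}

\title[Griffiths groups via unipotent cycle classes]{Griffiths groups of supersingular abelian varieties via unipotent cycle classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Griffiths group of codimension two cycles on every supersingular abelian variety $A$ over $\overline{\F}_p$. It is the torsion subgroup of $H^4(A,\Z_p(2))$, which is the group of points of a connected unipotent group of dimension $\binom g3$, where $g=\dim A$. As an application, the Griffiths group is infinite in every codimension from $2$ to $g-1$. This settles a question left open by Schoen and Gordon--Joshi, and shows that a vanishing theorem in the literature is incorrect. The cycles come from modified diagonals of Fermat curves and are detected by the Cartier operator.
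\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation \texorpdfstring{\&}{and} context}
In \cite{Sch}, Schoen studied the Griffiths group $\Griff^2=\CH^2_{\hom}/\CH^2_{\mathrm{alg}}$ of the cube of the Fermat cubic over $k=\overline{\F}_p$. When the cubic is ordinary, he found a nonzero divisible subgroup. When it is supersingular, he showed that only $p$-primary torsion can occur. Building on work of Fakhruddin \cite{Fak}, Gordon and Joshi extended the second result.

\begin{theorem}[{\cite[Theorem 5.1 and its proof]{GJ}}]\label{gj}
Let $A$ be a supersingular abelian variety over $k$. Then $\CH^2(A)_{\hom}$ is a torsion group and $\Griff^2(A)$ is a $p$-primary torsion group.
\end{theorem}

They left open whether there is any $p$-torsion. Gregory \cite{Gre} later stated that there is none, so that $\Griff^2(A)=0$. We will see that the group is in fact infinite as soon as $\dim A\ge3$.

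The prime $p$ is special for a reason that goes back to Milne \cite{Mil} and Illusie--Raynaud \cite{IR}: syntomic cohomology can contain unipotent groups of positive dimension, even when crystalline cohomology is torsion-free. The group relevant to us has the following description.

\begin{definition}\label{defU}
Let $X$ be smooth and projective over $k$, with torsion-free crystalline cohomology $H^*(X)$ and degenerate Hodge--de Rham spectral sequence. Let $\varphi$ be the Frobenius, and put $\varphi_r=p^{-r}\varphi$ and $N^rH^i(X)=\{x\in H^i(X):\varphi_rx\in H^i(X)\}$. We define
\[
U^r(X):=\operatorname{coker}\bigl(\varphi_r-1\colon N^rH^{2r-1}(X)\to H^{2r-1}(X)\bigr).
\]
\end{definition}

This is a subgroup of $H^{2r}(X,\Z_p(r))$, and it contains the class of every cycle whose crystalline class vanishes. Work of Gros--Suwa \cite{GS} implies that $\Griff^2(A)$ embeds in $U^2(A)$. The problem is therefore to construct cycles, and to compute their classes. The first example needs very little machinery.

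\begin{example}[Corollary \ref{notdiv}]\label{ex2}
Let $p=2$ and let $E$ be the supersingular elliptic curve $y^2+y=x^3$. The regular form $dx$ is exact, and the Cartier operator sends $x\,dx$ to $dx\neq0$. It follows that the modified diagonal of $E^3$ is nonzero in $\Griff^2(E^3)$.
\end{example}

\subsection{Main theorems}
We first find a source of cycles in every characteristic.

\begin{theorem}[Corollary \ref{fermatcor}]
Let $N>p$ be prime to $p$, and let $C$ be the Fermat curve of degree $N$ over $k$. The modified diagonal of $C^3$ is not divisible by $p$ in $\CH^2(C^3)$. In particular, it is not algebraically equivalent to zero.
\end{theorem}

The invariant used here is a triple product of differentials. It plays the role that the harmonic volume plays in Harris's work on the Fermat quartic \cite{Har}; see also Bloch \cite{Blo}.

Next, we choose Fermat curves whose Dieudonn\'e modules have supersingular summands that are close to being free on one generator. Such summands have enough maps to the Dieudonn\'e module of any supersingular abelian variety for the modified diagonals to produce every class in $U^2$.

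\begin{maintheorem}[see Section \ref{proofs}]\label{A}
Let $A$ be a supersingular abelian variety of dimension $g$ over $k=\overline{\F}_p$. The syntomic cycle class map induces isomorphisms
\[
\CH^2(A)[p^\infty]\xrightarrow{\ \sim\ }\Griff^2(A)\xrightarrow{\ \sim\ }U^2(A)=H^4(A,\Z_p(2))_{\mathrm{tors}}.
\]
This is the group of $k$-points of a connected perfect unipotent group of dimension $\binom g3$. If $g=3$, or if $A$ is superspecial, it is isomorphic to the additive group of $k^{\binom g3}$.
\end{maintheorem}

Thus $\Griff^2(A)$ is given by an explicit formula in the Dieudonn\'e module of $A$. In the remaining codimensions we obtain the following.

\begin{maintheorem}[see Section \ref{proofs}]\label{B}
Let $A$ be a supersingular abelian variety of dimension $g$ over $\overline{\F}_p$. Then $\Griff^r(A)$ is infinite for every $r$ with $2\le r\le g-1$.
\end{maintheorem}

\begin{remark}
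Theorem \ref{A} contradicts \cite[Theorem 4.1]{Gre} (we follow the arXiv version), as does Example \ref{ex2}. The proof given there asserts that the cokernel of
\[
\CH^2(A)_{\mathrm{alg}}[p^\infty]\to H^3(A,\Q_p/\Z_p(2))
\]
is divisible, because the image lies in the divisible subgroup $H^3(A,\Z_p(2))\otimes\Q_p/\Z_p$. This step requires that subgroup to be the whole group, that is, it requires $H^4(A,\Z_p(2))$ to be torsion-free. By Proposition \ref{structure}, the subgroup is zero and the whole group is $U^2(A)$.
\end{remark}

We do not determine $\Griff^r(A)$ for $2<r<g$.

\begin{question}
Is $\Griff^r(A)\to U^r(A)$ an isomorphism for every $r$?
\end{question}

\subsection{Outline}
In Section \ref{s2}, we describe $U^r(A)$ and relate it to closed differential forms. In Section \ref{s3}, we construct the triple product and evaluate it on Fermat curves. In Section \ref{s4}, we choose the curves and characters to be used. In Section \ref{s5}, we transport the modified diagonals to $A$ and prove Theorems \ref{A} and \ref{B}.

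\subsection{Notation \texorpdfstring{\&}{and} conventions}
\begin{enumerate}
\item Throughout, $k=\overline{\F}_p$, $W=W(k)$, $K=W[1/p]$, and $\sigma$ is the Frobenius of $W$. We write $H^i(X)=H^i_{\mathrm{cris}}(X/W)$ and $H^i(X,\Z_p(r))=H^{i-r}(X_{\mathrm{pro\acute et}},W\Omega^r_{\log})$.
\item For an abelian variety $A$ we put $D(A)=H^1(A)$ and $V=p\varphi^{-1}$. Thus $H^i(A)=\bigwedge^iD(A)$. It is supersingular if all slopes of $D(A)$ are $1/2$, or equivalently if it is isogenous to a power of a supersingular elliptic curve \cite{Oor}. In that case $\ell$-adic and crystalline homological equivalence agree \cite{Fak}. We use the crystalline one.
\item The sheaves of exact and closed forms are $B^r\subset Z^r\subset\Omega^r$, with the $k$-linear structure of $\Omega^r$. The Cartier operator $\cC\colon Z^r\to\Omega^r$ is $p^{-1}$-linear.
\item The fractional part of $a$ is $\langle a\rangle$. We suppress signs in cup products and boundary maps that depend only on the degrees.
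\end{enumerate}

\section{Unipotent cycle classes}\label{s2}

\subsection{Generalities on syntomic cohomology}
Let $X$ be smooth and projective over $k$. The Nygaard subcomplex of the de Rham--Witt complex is
\[
\cN^r=\bigl(p^{r-1}VW\cO\to\cdots\to VW\Omega^{r-1}\to W\Omega^r\to W\Omega^{r+1}\to\cdots\bigr).
\]
By \cite[Proposition 8.4]{BMS}, there is an exact sequence of complexes of pro-\'etale sheaves
\begin{equation}\label{nyg}
0\to W\Omega^r_{\log}[-r]\to\cN^r\xrightarrow{\varphi_r-1}W\Omega^\bullet\to0 .
\end{equation}
Let $\partial\colon H^{i-1}(X)\to H^i(X,\Z_p(r))$ be its boundary map, which commutes with pullbacks. Multiplication by a section of $W\Omega^s_{\log}$ maps \eqref{nyg} to the same sequence for $r+s$. Hence, for $y\in H^j(X,\Z_p(s))$ with crystalline image $y_{\mathrm{cris}}$,
\begin{equation}\label{module}
\partial(x)\cup y=\partial(x\cup y_{\mathrm{cris}}).
\end{equation}

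We use the cycle class maps $\cl\colon\CH^r(X)\to H^{2r}(X,\Z_p(r))$ of \cite{Gro}; see also \cite{GL}. They lift the crystalline classes and are given by $d\log$ on divisors. They commute with products, pullbacks and proper pushforwards, and the projection formula holds.

\begin{lemma}\label{mo}
For $X$ as in Definition \ref{defU}, there is an exact sequence
\[
0\to U^r(X)\xrightarrow{\ \partial\ }H^{2r}(X,\Z_p(r))\to H^{2r}(X).
\]
\end{lemma}

\begin{proof}
It suffices to recall why $H^i(X,\cN^r)\to H^i(X)$ is injective with image $N^rH^i(X)$ for all $i$. This is clear for $r=0$; suppose it holds for $r$. The map $\varphi_r$ induces a quasi-isomorphism $\cN^r/\cN^{r+1}\simeq\tau^{\le r}\Omega^\bullet$ \cite[Lemma 8.2]{BMS}. By the Mazur--Ogus theorem \cite[Theorem 8.26]{BO}, $H^i(X,\tau^{\le r}\Omega^\bullet)$ is a subspace of $H^i(X)/p$, and $\varphi_r$ maps $N^rH^i(X)$ onto it. The long exact sequence now gives the assertion for $r+1$.
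\end{proof}

The lemma applies to abelian varieties and to products of curves. We write $[x]$ for the class of $x\in H^{2r-1}(X)$ in $U^r(X)$.

\subsection{Supersingular abelian varieties}
Let $A$ be supersingular of dimension $g$.

\begin{proposition}\label{structure}
\begin{enumerate}
\item The map $\varphi_r-1$ is bijective on $H^{2r-1}(A)\otimes K$. The group $U^r(A)$ is killed by a power of $p$, and is the torsion subgroup of $H^{2r}(A,\Z_p(r))$.
\item $U^2(A)$ is the group of $k$-points of a connected perfect unipotent group of dimension $\binom g3$. It is isomorphic to $k^{\binom g3}$ if $g=3$ or if $A$ is superspecial.
\item $H^3(A,\Z_p(2))=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $H=H^{2r-1}(A)$, which has slope $r-\frac12$. The operator $\psi=\varphi_r^{-1}$ on $H\otimes K$ is topologically nilpotent, so $\varphi_r-1=(1-\psi)\varphi_r$ is bijective there. Put $H'=\varphi_r(N^rH)=H\cap\psi^{-1}H$, and choose a $\psi$-stable lattice $H_0\subset H'$. Then $(1-\psi)H_0=H_0$, and we get an exact sequence
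\[
0\to H'/H_0\xrightarrow{1-\psi}H/H_0\to U^r(A)\to0 .
\]
Together with Lemma \ref{mo}, this proves (1).

A $W$-module of length $m$ is the group of points of a connected perfect unipotent group of dimension $m$, and $1-\psi$ is a homomorphism of such groups. So $U^r(A)$ is also such a group \cite{Ser}, of dimension equal to the length of $H/H'$. The elementary divisors of $\varphi$ on $D(A)$ are $1$ and $p$, each occurring $g$ times. For $r=2$, those of $\psi$ are therefore $p^2,p,1,p^{-1}$, and the last occurs $\binom g3$ times. Hence $H/H'\simeq k^{\binom g3}$. For $g=3$ the group has dimension one, so it is the perfection of $\mathbb G_a$. If $A$ is superspecial, then $\psi^2H=pH$, so we may take $H_0=H'$. This proves (2).

On $H^2(A)$, the operator $p^2\varphi^{-1}$ is integral and topologically nilpotent. Hence $\varphi_2-1\colon N^2H^2(A)\to H^2(A)$ is surjective. Since $\varphi_2-1$ is injective on $N^2H^3(A)$, (3) follows from \eqref{nyg}.
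\end{proof}

\begin{corollary}\label{inj}
The map $\cl$ induces a homomorphism $\Griff^r(A)\to U^r(A)$, and it is injective on $\CH^2(A)[p^\infty]$.
\end{corollary}

\begin{proof}
Algebraically trivial cycles form a divisible group, while $U^r(A)$ has finite exponent. This gives the first claim. Gros and Suwa construct an injection $\CH^2(A)[p^\infty]\to H^3(A,\Q_p/\Z_p(2))$ whose composite with the Bockstein map is $\pm\cl$ \cite[III, Propositions 1.16, 1.21 and 3.4]{GS}. The Bockstein map is injective by Proposition \ref{structure}(3).
\end{proof}

\subsection{Reduction to closed forms}
Reduction modulo $p$ gives $W\Omega^r_{\log}\to Z^r$, and hence a multiplicative map $\rho\colon H^{2r}(X,\Z_p(r))\to H^r(X,Z^r)$. Let $\mu\colon H^{2r-1}_{\mathrm{dR}}(X)\to H^r(X,Z^r)$ be the boundary map of
\begin{equation}\label{mv}
0\to Z^r[-r]\to\Omega^{\ge r}\oplus\tau^{\le r}\Omega^\bullet\xrightarrow{(a,b)\mapsto b-a}\Omega^\bullet\to0 .
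\end{equation}
The map $\mu$ is $k$-linear and functorial, and it is defined over any field of definition of $X$.

\begin{lemma}\label{reduction}
For $x\in H^{2r-1}(X)$ with reduction $\bar x$, we have $\rho(\partial x)=\mu(\bar x)$.
\end{lemma}

\begin{proof}
The reduction $W\Omega^\bullet\to\Omega^\bullet$ kills the image of $V$, so it sends $\cN^r$ into $\Omega^{\ge r}$. In degree $i\ge r$ we have $\varphi_r=p^{i-r}F$, and $dF=pFd$. So the reduction sends $\varphi_r\cN^r$ into $\tau^{\le r}\Omega^\bullet$. The map $y\mapsto(\bar y,\overline{\varphi_ry})$ therefore defines a morphism from \eqref{nyg} to \eqref{mv}, which is the reduction map on both outer terms.
\end{proof}

\section{Modified diagonals modulo \texorpdfstring{$p$}{p}}\label{s3}

\subsection{A triple product of differentials}
Let $C$ be a smooth projective connected curve with a point $o$, and put $X=C^3$. For nonempty $I\subset\{1,2,3\}$, let $\Delta_I\subset X$ be the curve on which the coordinates in $I$ are equal and the others are $o$. The modified diagonal of Gross--Schoen \cite{GrS} is
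\[
\delta=\sum_I(-1)^{|I|-1}\Delta_I\in\CH^2(X).
\]
Its crystalline class vanishes by the K\"unneth formula.

\begin{construction}\label{triple}
Let $\omega_1,\omega_2\in H^0(C,\Omega^1)$ be killed by $\cC$, and let $\xi\in H^1(C,\cO)$. Locally $\omega_2=df$ for a regular function $f$, which is unique up to a $p$-th power. Since $\cC(u^p\omega_1)=u\,\cC(\omega_1)=0$, the form
\[
\theta:=\cC(f\omega_1)\in H^0(C,\Omega^1)
\]
is well defined. It can be computed using any rational primitive $f$. In the same way, the local forms $\pr_2^*f\cdot\pr_1^*\omega_1$ define a global section of $\Omega^1_X/B^1_X$. This sheaf is an $\cO_X$-module through $p$-th powers, so we may multiply the section by $\pr_3^*\xi$. We obtain $\gamma\in H^1(X,\Omega^1/B^1)$. Since $Z^2\wedge B^1\subset B^3$, we can define a $p^{-1}$-linear map
\[
T\colon H^2(X,Z^2)\to k,\qquad T(\alpha)=\tr_X\,\cC(\alpha\wedge\gamma).
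\]
\end{construction}

\begin{proposition}\label{value}
We have $T(\rho\,\cl(\delta))=\pm\tr_C(\theta\cup\xi)$.
\end{proposition}

\begin{proof}
Let $Y$ be smooth and projective of dimension $n$, and let $S\subset Y$ be a smooth divisor with class $c_1(S)\in H^1(Y,Z^1)$. We claim that for $\beta\in H^{n-1}(Y,\Omega^{n-1}/B^{n-1})$,
\begin{equation}\label{res}
\tr_Y\,\cC(c_1(S)\wedge\beta)=\pm\tr_S\,\cC(\beta|_S).
\end{equation}
If $t$ is a local equation of $S$, then $\eta\mapsto\cC(d\log t\wedge\eta)$ is a map $\Omega^{n-1}/B^{n-1}\to\Omega^n(S)/\Omega^n$ that does not depend on $t$. As $\cC$ commutes with residues, it is identified with $\eta\mapsto\cC(\eta|_S)\in\Omega_S^{n-1}$. On \v Cech cocycles, its composite with the boundary map to $H^n(Y,\Omega^n)$ sends $\beta$ to $\cC(c_1(S)\wedge\beta)$. That boundary map preserves traces, which proves \eqref{res}.

Each $\Delta_I$ is a transversal intersection of two smooth divisors. Applying \eqref{res} twice gives $T(\rho\,\cl(\Delta_I))=\pm\tr\,\cC(\gamma|_{\Delta_I})$. For the small diagonal this is $\pm\tr_C(\theta\cup\xi)$. On every other $\Delta_I$, one coordinate is constant. According as it is the first, second or third, $\omega_1$ restricts to zero, $f\omega_1$ restricts to an exact form, or $\xi$ restricts to zero. In each case $\gamma|_{\Delta_I}=0$.
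\end{proof}

\begin{corollary}\label{notdiv}
If $\theta\ne0$, then $\delta\notin p\,\CH^2(C^3)$. In particular, $\delta$ is not algebraically equivalent to zero.
\end{corollary}

\begin{proof}
By Serre duality we can choose $\xi$ with $\tr_C(\theta\cup\xi)\neq0$. Then $T\circ\rho\circ\cl$ is a homomorphism $\CH^2(C^3)\to k$ that does not vanish on $\delta$.
\end{proof}

\subsection{Fermat curves}\label{fermat}
Let $N\ge3$ be prime to $p$. Let $C$ be the projective curve $x^N+y^N=1$, and put $t=x^N$. The group $G=\mu_N\times\mu_N$ acts by scaling $x$ and $y$. We write its characters additively, as triples $\chi=(a,b,c)\in(\Z/N)^3$ with sum zero, where $\chi(\zeta,\zeta')=\zeta^a\zeta'^b$.

We recall the standard description of $H^1(C)$; see \cite{Kat}. It is the direct sum of rank one eigenspaces $H_\chi$, indexed by the triples with no zero entry. The sum $\langle a/N\rangle+\langle b/N\rangle+\langle c/N\rangle$ is $1$ or $2$, and we call $\chi$ \emph{holomorphic} when it is $1$. Exactly one of $\chi$ and $-\chi$ is holomorphic. The space $H^0(C,\Omega^1)$ has a basis of eigenvectors
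\[
\omega_\chi=\frac{x^ay^b\,dt}{t(1-t)},\qquad a,b,c>0,\quad a+b+c=N .
\]
Since $H^0(C,\Omega^1)$ is the kernel of $\varphi$ modulo $p$, we have
\begin{equation}\label{frob}
\varphi(H_\chi)=pH_{p\chi}\ \text{ if $\chi$ is holomorphic},\qquad\varphi(H_\chi)=H_{p\chi}\ \text{ otherwise}.
\end{equation}

For the rest of this section, fix positive integers $a,b,c$ with
\begin{equation}\label{abc}
a+b+c=N,\qquad p\nmid a,\qquad c\equiv N\pmod p .
\end{equation}
Put $\chi_1=(a,b,c)$, $\chi_2=(b,c,a)$ and $\chi_3=(c,a,b)$. Note that $\chi_1+\chi_2+\chi_3=0$.

\begin{lemma}\label{cartier}
The forms $\omega_1=\omega_{\chi_1}$ and $\omega_2=\omega_{\chi_2}$ are exact, and the associated form $\theta$ is nonzero.
\end{lemma}

\begin{proof}
Write $\sim$ for equality up to multiplication by the $p$-th power of a nonzero rational function. Choose $1\le u\le p-1$ with $a+uN\equiv0\pmod p$. As $b\equiv-a\pmod p$, we have
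\[
x^a\sim t^{p-u},\qquad x^b\sim t^u,\qquad y^b\sim(1-t)^u,\qquad y^c\sim1-t .
\]
Hence $\omega_1\sim t^{p-1-u}(1-t)^{u-1}dt$ and $\omega_2\sim t^{u-1}dt$. Both polynomials have degree at most $p-2$, so both forms are exact. We may take $f\sim t^u$, and then $f\omega_1\sim t^{p-1}(1-t)^{u-1}dt$. Since $u-1<p$, the Cartier operator sends the last form to $dt\ne0$.
\end{proof}

\begin{corollary}\label{fermatcor}
If $N>p$, then $\delta\notin p\,\CH^2(C^3)$.
\end{corollary}

\begin{proof}
Take $(a,b,c)=(1,p-1,N-p)$, and apply Lemma \ref{cartier} and Corollary \ref{notdiv}.
\end{proof}

We need a more precise version, which locates the nonzero part of $\cl(\delta)$. From now on take $o=(1,0)$. By Lemma \ref{mo}, we can choose $w\in H^3(C^3)$ with $\cl(\delta)=\partial w$.

\begin{proposition}\label{unit}
Let $\F_Q$ contain $\mu_N$, and let $v_i$ be a generator of $H_{-\chi_i}$ defined over $W(\F_Q)$. In the decomposition of $w$ under $G^3$, the coefficient of $v_1\otimes v_2\otimes v_3$ reduces modulo $p$ to an element of $\F_Q^\times$.
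\end{proposition}

\begin{proof}
The form $\theta\neq0$ is an eigenvector with character $p^{-1}(\chi_1+\chi_2)=-p^{-1}\chi_3$. Choose an eigenvector $\xi$ with $\tr_C(\theta\cup\xi)\ne0$. Its character is $p^{-1}\chi_3$, so $\gamma$ is an eigenvector of $G^3$ with character $(\chi_1,\chi_2,\chi_3)$. The trace is invariant under $G^3$. Hence $T$ vanishes on every eigenspace of $H^2(X,Z^2)$ except the one for $(-\chi_1,-\chi_2,-\chi_3)$. By Proposition \ref{value}, the component $\alpha$ of $\rho\,\cl(\delta)$ in that eigenspace is nonzero.

The corresponding eigenspace of $H^3(X)$ is generated by $v_1\otimes v_2\otimes v_3$. If $c_0$ is the coefficient in question, Lemma \ref{reduction} gives
\[
\alpha=\bar c_0\cdot\mu(\bar v_1\otimes\bar v_2\otimes\bar v_3).
\]
Both $\alpha$ and $\mu(\bar v_1\otimes\bar v_2\otimes\bar v_3)$ are defined over $\F_Q$, because $\delta$, the $v_i$ and the action of $G^3$ are. Thus $\bar c_0\in\F_Q^\times$.
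\end{proof}

\section{A family of supersingular characters}\label{s4}

\subsection{Jacobi sums}
We now choose $N$ and $(a,b,c)$.

\begin{construction}\label{family}
Fix $n_0\ge1$. For a large odd integer $\ell$, put $n=\ell n_0$ and $q=p^n$. Write
\[
(q^4-1)(q+1)=dN,
\]
with $N$ odd and $d$ a power of $2$. Since $\ell$ is odd, $d$ does not depend on $\ell$. Also $p\nmid d$, as $d=1$ when $p=2$. For large $\ell$ we have $N>q^4$, and we put
\[
(a,b,c)=(1,\ q^4-1,\ N-q^4).
\]
This triple satisfies \eqref{abc}. Let $\chi_1,\chi_2,\chi_3$ be as in Section \ref{fermat}.
\end{construction}

\begin{proposition}\label{pure}
For large $\ell$, the order of $p$ modulo $N$ is a multiple $2M$ of $4n$. Put $Q=p^{2M}$. The Frobenius of $C$ over $\F_Q$ acts by $p^M$ on $H_{j\chi_i}$, for all $j\in(\Z/N)^\times$ and all $i$.
\end{proposition}

\begin{proof}
The odd part $N'$ of $q^2+1$ divides $N$, and $N'\ge(q^2+1)/2$. The order of $p$ modulo $N'$ divides $4n$ but not $2n$. It is therefore $4n$ or at most $4n/3$, and the latter is impossible for large $\ell$ by the size of $N'$. This gives the first claim.

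Let $\tau$ denote the Gauss sum over $\F_Q$. As $N$ is odd, characters of order $N$ are trivial on $-1$. By Weil's formula \cite{Wei} (see \cite{Kat} for crystalline cohomology), the eigenvalue on $H_{j\chi_i}$ is
\[
-\tau(\vartheta^a)\,\tau(\vartheta^b)\,\tau(\vartheta^c)/Q
\]
for some character $\vartheta$ of $\F_Q^\times$ of order $N$. Gauss sums are unchanged when the character is raised to the $p$-th power. Thus $\tau(\vartheta^a)\tau(\vartheta^c)=\tau(\vartheta)\tau(\vartheta^{-1})=Q$, and the eigenvalue is $-\tau(\vartheta^b)$. The character $\vartheta^b$ is nontrivial of order dividing $q+1$. It comes by the norm from a character of $\F_{q^2}^\times$, whose Gauss sum is $\pm q$ by Stickelberger's theorem \cite[Theorem 5.16]{LN}. The Davenport--Hasse theorem \cite[Theorem 5.14]{LN} gives $-\tau(\vartheta^b)=(\mp q)^{M/n}$. This is $p^M$, since $M/n$ is even.
\end{proof}

\begin{remark}
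The sign of the eigenvalue matters. It is what lets us absorb the coefficient of Proposition \ref{unit} at the end of the proof of Theorem \ref{surj}. The simpler curves of degree $q+1$ have Frobenius $-q$ over $\F_{q^2}$, so that step is not available for them.
\end{remark}

\subsection{The height function}
For $j\in\Z$, put $t_j=0$ if $p^j\chi_1$ is holomorphic and $t_j=1$ otherwise. Using $\chi_2$ or $\chi_3$ gives the same sequence.

\begin{definition}
The \emph{height} is the function $h\colon\Z\to\frac12\Z$ with $h(0)=0$ and $h(j+1)-h(j)=\frac12-t_j$. We call $j$ a \emph{local minimum} if $t_{j-1}=1$ and $t_j=0$.
\end{definition}

The next estimate is the sense in which the Frobenius orbit of $H_{-\chi_i}$ is close to being free on one generator.

\begin{proposition}\label{height}
Fix a real number $L$. For large $\ell$, the function $h$ has period $2M$, the integer $0$ is a local minimum, and $h(j)\ge L$ at every local minimum $j\not\equiv0\pmod{2M}$.
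\end{proposition}

\begin{proof}
Below, $O(1)$ denotes a quantity bounded independently of $\ell$. Put $s=4n$ and
\[
\beta_j=\langle p^j/N\rangle,\qquad\varepsilon_j=\langle p^j(q^4-1)/N\rangle=\langle p^jd/(q+1)\rangle .
\]
The three fractional parts attached to $p^j\chi_1$ are $\beta_j$, $\varepsilon_j$ and $1-\beta_{j+s}$. Hence $t_j=\beta_j+\varepsilon_j-\beta_{j+s}$. For $j\ge0$ it follows that
\[
h(j)=E(j)+B(j)-B(0),\qquad E(j)=\sum_{0\le i<j}(\tfrac12-\varepsilon_i),\qquad B(j)=\sum_{j\le i<j+s}\beta_i .
\]
We have $B(j)\ge0$ and $B(0)\le q^4/N<1$. Moreover $\varepsilon_{i+n}=1-\varepsilon_i$, and
\begin{equation}\label{small}
\sum_{0\le i<n}\varepsilon_i\le\sum_{0\le i<n}\min(1,p^i\varepsilon_0)=O(1).
\end{equation}
So $E$ has period $2n$, and $E(j)\ge\frac12\operatorname{dist}(j,2n\Z)-O(1)$. In particular, $h$ has period $2M$. Now let $j\geq 0$, and let $j_0$ be a nearest multiple of $2n$. There are three cases.

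\emph{Case 1: $|j-j_0|\ge n/2$.} Then $h(j)\ge n/4-O(1)$.

\emph{Case 2: $|j-j_0|<n/2$ and $2M\nmid j_0$.} We claim that $B(j_0)\ge n-O(1)$. Since $B$ changes by at most $1$ at each step, this gives $h(j)\ge n/2-O(1)$.

Note that $\varepsilon_{j_0}=\varepsilon_0$. If $t_{j_0}=1$, then $1-\beta_{j_0}\le\varepsilon_0$. Hence $1-\beta_{j_0+i}\le\min(1,p^i\varepsilon_0)$, and the claim follows from \eqref{small}. If $t_{j_0}=0$, then $\beta_{j_0+s}=\beta_{j_0}+\varepsilon_0$. Consider the integer
\[
m=q^4\beta_{j_0}-\beta_{j_0+s}=(q^4-1)(\beta_{j_0}-\beta_0).
\]
It is positive, because $p^{j_0}\not\equiv1\pmod N$. Modulo $q^4-1$, it is congruent to $d(p^{j_0}-1)/(q+1)$. As $q^2-1$ divides $p^{j_0}-1$, we see that $q-1$ divides $m$.

A positive multiple of $q-1$ has base $p$ digit sum at least $n(p-1)$. Indeed, replacing a number by the sum of its base $q$ digits preserves its class modulo $q-1$ and does not increase its base $p$ digit sum, and repeating this leads to $q-1$. The base $p$ digits of $m$ are the numbers $p\beta_i-\beta_{i+1}$ for $j_0\le i<j_0+s$. Their sum is $(p-1)B(j_0)-\varepsilon_0$. Thus $B(j_0)\ge n$, proving the claim.

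\emph{Case 3: $|j-j_0|<n/2$ and $2M\mid j_0$.} We show that $j_0$ is a local minimum, and the only one in this range. By periodicity, it is enough to show that $t_i=0$ for $0\le i\le n/2$ and $t_{-i}=1$ for $1\le i\le n$.

In the first range, $\beta_i+\varepsilon_i\le p^iq^4/N<1$ for large $\ell$, so $t_i=0$. In the second, $p^i\varepsilon_{-i}\equiv\varepsilon_0\pmod1$, and $p^i\varepsilon_{-i}\neq\varepsilon_0$ since $p\nmid d$. Therefore $\varepsilon_{-i}>p^{-i}>p^{s-i}/N=\beta_{s-i}$, which gives $t_{-i}=1$. This completes the proof.
\end{proof}

\section{Griffiths groups}\label{s5}

Let $A$ be a supersingular abelian variety and put $D=D(A)$. Let $I\subset U^2(A)$ be the image of $\Griff^2(A)$. It is a $\Z_p$-submodule, since $U^2(A)$ is killed by a power of $p$.

\subsection{Transporting the modified diagonal}
Let $C$ be a curve as in Construction \ref{family}, with $\ell$ large, and let $J$ be its Jacobian. Let $e\in\Z[1/N][G]$ be the idempotent that projects onto the characters $j\chi_i$, for $j\in(\Z/N)^\times$ and $i=1,2,3$. Call a map $H^1(C)\to D$ \emph{admissible} if it is $W$-linear, commutes with $\varphi$, and vanishes on $(1-e)H^1(C)$.

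\begin{lemma}\label{tate}
Every admissible map is a $\Z_p$-linear combination of maps $\lambda^*$ with $\lambda\in\Hom(A,J)$.
\end{lemma}

\begin{proof}
Let $J_e\subset J$ be the image of $N^2e$. Since $p\nmid N$, restriction identifies $eH^1(C)$ with $D(J_e)$ and kills $(1-e)H^1(C)$. By Proposition \ref{pure}, $J_e$ is supersingular. The injection
\[
\Hom(A,J_e)\otimes\Z_p\to\Hom_{W,\varphi}(D(J_e),D)
\]
is therefore a map between modules of the same rank $4\dim A\dim J_e$. Its cokernel is torsion-free, since a homomorphism that kills $A[p]$ is divisible by $p$. So it is bijective.
\end{proof}

Recall that $\cl(\delta)=\partial w$. Let $w'$ be the K\"unneth component of $w$ in $H^1(C)^{\otimes3}$. For maps $g_i\colon H^1(C)\to D$, write $g_1\wedge g_2\wedge g_3$ for the induced map $H^1(C)^{\otimes3}\to\bigwedge^3D=H^3(A)$.

\begin{proposition}\label{transport}
If $g_1,g_2,g_3$ are admissible, then $[(g_1\wedge g_2\wedge g_3)(w')]\in I$.
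\end{proposition}

\begin{proof}
By Lemma \ref{tate} and trilinearity, it suffices to treat maps $g_i=\lambda_i^*$. Pull back the Poincar\'e bundle, normalized along $o$, by $\lambda_i$ to a line bundle on $C\times A$. Its crystalline class lies in $H^1(C)\otimes H^1(A)$, and corresponds to $\pm\lambda_i^*$ under Poincar\'e duality on $C$. Let $L_i\in\CH^1(C^3\times A)$ be its pullback along the $i$-th factor, and put
\[
z=\pr_{A*}\bigl(\pr_{C^3}^*\delta\cdot L_1L_2L_3\bigr)\in\CH^2(A).
\]
This cycle is homologically trivial, because $\delta$ is.

Each K\"unneth component of $w$ other than $w'$ involves a factor $H^2(C)$, and so is killed by the crystalline class of $L_1L_2L_3$. The product of $w$ with that class is therefore $[\mathrm{pt}]\otimes y$, where $y=\pm(g_1\wedge g_2\wedge g_3)(w')$. Using \eqref{module} twice and then the projection formula, we get
\[
\cl(z)=\pr_{A*}\,\partial([\mathrm{pt}]\otimes y)=\pr_{A*}\bigl(\cl(\mathrm{pt}\times A)\cup\pr_A^*\partial y\bigr)=\partial y.\qedhere
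\]
\end{proof}

\subsection{Algebraicity of torsion classes}

\begin{theorem}\label{surj}
We have $I=U^2(A)$.
\end{theorem}

\begin{proof}
Put $U=U^2(A)$. Since $U$ is killed by a power of $p$, it is enough to prove that $I+pU=U$.

The isocrystal $D\otimes K$ has a basis of vectors satisfying $\varphi^2v=pv$. This has two consequences. First, there is an integer $\kappa$ with $\varphi^jD\subset p^{\lceil j/2\rceil-\kappa}D$ for all $j\ge0$. Second, \emph{because $k=\overline{\F}_p$}, every element of $D$ is congruent modulo $pD$ to an element $m$ with $\varphi^{2n_0}m=p^{n_0}m$ for some $n_0$. To find $m$, approximate the coordinates in this basis by Witt vectors over a finite field.

It thus suffices to show that $[m_1\wedge m_2\wedge m_3]\in I+pU$ when the $m_i\in D$ satisfy this equation for a common $n_0$. Apply Construction \ref{family} to $n_0$. Take $\ell$ so large that Propositions \ref{pure} and \ref{height} hold, with $L=\kappa+1$. Then $n_0\mid M$, so
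\begin{equation}\label{periodic}
\varphi^{2M}m_i=p^Mm_i .
\end{equation}

\emph{Step 1: admissible maps.} Choose generators $v_i$ of $H_{-\chi_i}$ defined over $W(\F_Q)$. By Proposition \ref{pure}, $\varphi^{2M}v_i=p^Mv_i$. Put
\[
b_{i,j}=p^{h(j)-j/2}\varphi^jv_i,\qquad\text{so that}\qquad\varphi(b_{i,j})=p^{t_j}b_{i,j+1}.
\]
The element $b_{i,j}$ depends only on $j$ modulo $2M$. By \eqref{frob}, it generates $H_{-p^j\chi_i}$. For fixed $i$, these $2M$ eigenspaces are distinct. Define a $W$-linear map $g_i\colon H^1(C)\to D\otimes K$ by
\[
g_i(b_{i,j})=p^{h(j)-j/2}\varphi^jm_i,
\]
and by zero on all other eigenspaces. By \eqref{periodic}, it is well defined and commutes with $\varphi$.

We check that $g_i$ takes values in $D$. We have $g_i(b_{i,0})=m_i$. At any local minimum $j\not\equiv0$, the inequality $h(j)\ge\kappa+1$ gives
\begin{equation}\label{deep}
g_i(b_{i,j})\in pD .
\end{equation}
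If $j$ is not a local minimum, then either $t_{j-1}=0$ and $b_{i,j}=\varphi(b_{i,j-1})$, or $t_j=1$ and $b_{i,j}=V(b_{i,j+1})$. In both cases the new index has smaller height. So induction on the height shows that $g_i(b_{i,j})\in D$ for all $j$. Thus $g_i$ is admissible.

\emph{Step 2: isolating one orbit.} The set of characters $(-p^j\chi_1,-p^j\chi_2,-p^j\chi_3)$ of $G^3$ is stable under multiplication by $p$. The projector $\pi$ onto these characters therefore lies in $\Z_p[G^3]$. Admissible maps remain admissible when composed with elements of $G$. So Proposition \ref{transport} shows that $I$ contains the class of
\[
(g_1\wedge g_2\wedge g_3)(\pi w')=\sum_{j\in\Z/2M}c_jy_j,\qquad y_j=g_1(b_{1,j})\wedge g_2(b_{2,j})\wedge g_3(b_{3,j}).
\]
Here $c_j\in W$ is the coefficient of $b_{1,j}\otimes b_{2,j}\otimes b_{3,j}$ in $w$. It does not depend on the $m_i$.

\emph{Step 3: only $j=0$ survives modulo $p$.} We have $\varphi(y_j)=p^{3t_j}y_{j+1}$, and $[y]=[\varphi_2y]$ for all $y\in N^2H^3(A)$. Let $j\ne0$ in $\Z/2M$.
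\begin{itemize}
\item If $t_j=1$, then $c_jy_j\in N^2H^3(A)$, and $[c_jy_j]=p\,[\sigma(c_j)y_{j+1}]$.
\item If $t_{j-1}=0$, then $c_jy_j=\varphi_2\bigl(p^2\sigma^{-1}(c_j)y_{j-1}\bigr)$, and $[c_jy_j]=p^2[\sigma^{-1}(c_j)y_{j-1}]$.
\item Otherwise $j$ is a local minimum, and $y_j\in pH^3(A)$ by \eqref{deep}.
\end{itemize}
In all cases $[c_jy_j]\in pU$. Hence $[c_0\,m_1\wedge m_2\wedge m_3]\in I+pU$ for \emph{all} $m_1,m_2,m_3\in D$ satisfying \eqref{periodic}.

By Proposition \ref{unit}, $c_0$ is congruent modulo $p$ to some $c\in W(\F_Q)^\times$. Since $\sigma^{2M}(c)=c$, the element $c^{-1}m_1$ also satisfies \eqref{periodic}. Using it in place of $m_1$ gives $[m_1\wedge m_2\wedge m_3]\in I+pU$, as required.
\end{proof}

\subsection{Proofs of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{A}]
Torsion cycles are homologically trivial, so Corollary \ref{inj} gives maps
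\[
\CH^2(A)[p^\infty]\to\Griff^2(A)\to U^2(A)
\]
whose composite is injective. The first map is surjective by Theorem \ref{gj}, and the second by Theorem \ref{surj}. So both are bijective. The remaining assertions are Proposition \ref{structure}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
As $A$ is isogenous to a power of an elliptic curve, it has an abelian subvariety $A'$ of dimension $g-r+2\ge3$. There is an exact sequence
\[
0\to D(A/A')\to D\to D(A')\to0 .
\]
The crystalline class $\nu$ of $A'$ is pulled back from a point of $A/A'$. Thus it generates $\bigwedge^{2r-4}D(A/A')$, and $\varphi\nu=p^{r-2}\nu$. It follows that $x\mapsto x\wedge\nu$ factors as restriction to $A'$ followed by a split injection $H^3(A')\to H^{2r-1}(A)$.

By \eqref{module}, intersection with $A'$ induces the map $U^2(A)\to U^r(A)$ given by $[x]\mapsto[x\wedge\nu]$. By Theorem \ref{surj}, its image lies in the image of $\Griff^r(A)$. We show that its image is infinite.

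Suppose that $[x\wedge\nu]=0$. Write $x=(\varphi_2-1)x_1$ with $x_1\in H^3(A)\otimes K$. Then $x\wedge\nu=(\varphi_r-1)(x_1\wedge\nu)$. As $\varphi_r-1$ is injective, $x_1\wedge\nu$ is integral, and hence so is $x_1|_{A'}$. Then $\varphi_2(x_1|_{A'})=(x+x_1)|_{A'}$ is integral too. So $x_1|_{A'}\in N^2H^3(A')$, and $[x|_{A'}]=0$.

The image of $U^2(A)\to U^r(A)$ therefore maps onto $U^2(A')$. The latter group is infinite by Proposition \ref{structure}(2), and the theorem follows.
\end{proof}

\begin{thebibliography}{BMS19}

\bibitem[BO78]{BO} P. Berthelot and A. Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem[BMS19]{BMS} B. Bhatt, M. Morrow and P. Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{129} (2019).

\bibitem[Blo84]{Blo} S. Bloch, \emph{Algebraic cycles and values of $L$-functions}, J. Reine Angew. Math. \textbf{350} (1984).

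\bibitem[Fak02]{Fak} N. Fakhruddin, \emph{On the Chow groups of supersingular varieties}, Canad. Math. Bull. \textbf{45} (2002).

\bibitem[GL00]{GL} T. Geisser and M. Levine, \emph{The $K$-theory of fields in characteristic $p$}, Invent. Math. \textbf{139} (2000).

\bibitem[GJ02]{GJ} B. B. Gordon and K. Joshi, \emph{Griffiths groups of supersingular abelian varieties}, Canad. Math. Bull. \textbf{45} (2002); arXiv:math/0110067.

\bibitem[Gre22]{Gre} O. Gregory, \emph{Torsion codimension $2$ cycles on supersingular abelian varieties}, arXiv:2204.10617.

\bibitem[Gro85]{Gro} M. Gros, \emph{Classes de Chern et classes de cycles en cohomologie de Hodge--Witt logarithmique}, M\'em. Soc. Math. France \textbf{21} (1985).

\bibitem[GS88]{GS} M. Gros and N. Suwa, \emph{Application d'Abel--Jacobi $p$-adique et cycles alg\'ebriques}, Duke Math. J. \textbf{57} (1988).

\bibitem[GS95]{GrS} B. Gross and C. Schoen, \emph{The modified diagonal cycle on the triple product of a pointed curve}, Ann. Inst. Fourier \textbf{45} (1995).

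\bibitem[Har83]{Har} B. Harris, \emph{Homological versus algebraic equivalence in a Jacobian}, Proc. Nat. Acad. Sci. U.S.A. \textbf{80} (1983).

\bibitem[IR83]{IR} L. Illusie and M. Raynaud, \emph{Les suites spectrales associ\'ees au complexe de de Rham--Witt}, Publ. Math. IH\'ES \textbf{57} (1983).

\bibitem[Kat81]{Kat} N. Katz, \emph{Crystalline cohomology, Dieudonn\'e modules, and Jacobi sums}, in: Automorphic forms, representation theory and arithmetic (Bombay, 1979), Tata Institute, 1981.

\bibitem[LN97]{LN} R. Lidl and H. Niederreiter, \emph{Finite fields}, 2nd ed., Cambridge University Press, 1997.

\bibitem[Mil76]{Mil} J. S. Milne, \emph{Duality in the flat cohomology of a surface}, Ann. Sci. \'Ecole Norm. Sup. \textbf{9} (1976).

\bibitem[Oor74]{Oor} F. Oort, \emph{Subvarieties of moduli spaces}, Invent. Math. \textbf{24} (1974).

\bibitem[Sch95]{Sch} C. Schoen, \emph{On the computation of the cycle class map for nullhomologous cycles over the algebraic closure of a finite field}, Ann. Sci. \'Ecole Norm. Sup. \textbf{28} (1995).

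\bibitem[Ser60]{Ser} J.-P. Serre, \emph{Groupes proalg\'ebriques}, Publ. Math. IH\'ES \textbf{7} (1960).

\bibitem[Wei49]{Wei} A. Weil, \emph{Numbers of solutions of equations in finite fields}, Bull. Amer. Math. Soc. \textbf{55} (1949).

\end{thebibliography}
\end{document}
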